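\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\flux}{flux}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\XXX}{\mathcal{X}}
\newcommand{\YYY}{\mathcal{Y}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\eps}{\epsilon}

\title[Liouville measure in negative curvature]{Liouville measure for geodesic flow on negatively curved manifolds of finite volume}
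\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge 2$, we determine which measure-preserving flows occur as the geodesic flow, with Liouville measure, of a complete Riemannian $n$-manifold of finite volume and sectional curvature at most $-1$. The only constraints are aperiodicity and the symmetry that reverses geodesics. In particular, such a geodesic flow need not be ergodic, and it can be isomorphic to a linear flow on a torus. The proof rests on a flexibility theorem for the scattering of geodesics in negative curvature.
\end{abstract}

\maketitle

\section{Introduction}

We determine the possible ergodic behaviour of Liouville measure on a complete manifold of finite volume with sectional curvature $K\le -1$. For closed manifolds, the geodesic flow is ergodic by Hopf \cite{Hopf} and Anosov \cite{Anosov}, and Bernoulli by Ornstein and Weiss \cite{OW}. In finite volume, Paulin, Pollicott and Schapira \cite[Chapter 7]{PPS} identify Liouville measure with an ergodic Gibbs measure, provided that the curvature is pinched and has bounded first derivatives. Dilsavor and Thompson \cite{DT} showed that Gibbs measures themselves need none of this regularity. For a group of finite critical exponent acting on a $\mathrm{CAT}(-1)$ space, and a bounded continuous potential with the Bowen property, they construct a Gibbs measure which has a product structure and is ergodic whenever it is finite.

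It is natural to ask whether the upper curvature bound alone also controls Liouville measure. Above all, do finite volume and negative curvature imply ergodicity? We show that they do not. In fact, they imply nothing beyond two obvious constraints.

A \emph{reversible flow} is a measurable measure-preserving flow $(F_t)_{t\in\RR}$ on a standard probability space $(Y,\nu)$, together with a measure-preserving involution $\iota$ such that $\iota F_t=F_{-t}\iota$. We call it \emph{free} if almost every orbit is non-periodic and is not mapped to itself by $\iota$. In other words, it is an essentially free action of $\mathrm{Isom}(\RR)$. Isomorphisms are required to intertwine $\iota$ and each $F_t$.

If $M$ is a complete Riemannian manifold of finite volume, then the geodesic flow $(g_t)_{t\in\RR}$ on $T^1M$ is a reversible flow for the normalized Liouville measure and the involution $v\mapsto -v$. The main theorem characterizes these flows in negative curvature.

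\begin{thmx}\label{thm:main}
Let $n\ge 2$. A reversible flow is isomorphic to the geodesic flow of a connected, oriented, complete $C^\infty$ Riemannian $n$-manifold of finite volume with $K\le -1$ if and only if it is free.
\end{thmx}

\begin{corx}\label{cor:examples}
For each $n\ge2$ and each of the following properties, there is a connected complete $n$-manifold of finite volume with $K\le-1$ whose geodesic flow has that property with respect to Liouville measure.
\begin{enumerate}[label=(\alph*)]
\item It is not ergodic, and every ergodic component has measure zero.
\item It is isomorphic to an irrational linear flow on the $2$-torus. Thus it is ergodic, has zero entropy, and is not weak mixing.
\item It is isomorphic to $(F_t\times F_{-t})$, where $(F_t)$ is any prescribed aperiodic flow.
\item On an invariant set of half the total measure, it is isomorphic to any prescribed aperiodic flow.
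\end{enumerate}
\end{corx}

A finite invariant quasi-product measure is ergodic \cite{Kai, DT}, so in (a) Liouville measure is not a quasi-product measure. In (b), unstable Jacobi fields grow at least like $e^t$ while the entropy vanishes, so Pesin's entropy formula fails.

The geometric input for Theorem \ref{thm:main} says that geodesics leaving a manifold can be sent back into it in any prescribed way. In \S\ref{s.prelim} we fix a closed hyperbolic $(n-1)$-manifold $V$. A boundary component is \emph{standard} if it is a convex slice in a warped product over $V$ or over the round sphere; see Definition \ref{def:standard}. For a union $\beta$ of boundary components of a manifold $Q$, let $P(\beta)$ be the set of outward unit vectors along $\beta$, with its flux measure. If $Q\subset Q'$, the \emph{return map} sends $v\in P(\beta)$ to the reverse of the vector with which its geodesic first re-enters $Q$.

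\begin{thmx}\label{thm:routing}
Let $Q$ be a compact oriented Riemannian $n$-manifold with $K\le-1$ and standard boundary. Let $\beta$ be a union of boundary components that meets every component of $Q$, and let $R$ be any flux-preserving measurable involution of $P(\beta)$. Then there are compact connected oriented manifolds $Q_j\supset Q$ with $K\le -1$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\vol(Q_j\setminus Q)\to0$;
\item $\partial Q_j$ consists of $\partial Q\setminus\beta$ and of strictly convex standard components at distance at least $1$ from $Q$;
\item the return maps $R_j$ of $Q_j$ converge to $R$ in measure.
\end{enumerate}
\end{thmx}

\subsection{Previous results}
Beyond pinched curvature, ergodicity has been proved under quantitative control of the geometry at infinity, for example by Pollicott and Weiss \cite{PW} and by Burns, Masur and Wilkinson \cite{BMW} for incomplete metrics. Non-compact surfaces are also the subject of the recent preprint \cite{Surf}. Riquelme proved Pesin's formula for pinched manifolds with bounded derivatives of curvature \cite{Riq2}. He also showed that Ruelle's inequality can fail for diffeomorphisms of non-compact manifolds \cite{Riq1}. Nguyen Phan \cite{NP} showed that the topology of finite volume manifolds with $K\le-1$ can be much wilder than in the pinched case. We know of no earlier complete negatively curved manifold of finite volume whose geodesic flow is not ergodic.

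The closest relative of Theorem \ref{thm:main} is the theorem of Arnoux, Ornstein and Weiss \cite{AOW}, who used cutting and stacking to realize every ergodic flow as a smooth flow on an open surface. The closest relatives of Theorem \ref{thm:routing} are results of Plakhov \cite{Pla} and of Angel, Burdzy and Sheffield \cite{ABS}, who approximate arbitrary reversible reflection laws by planar billiards. None of these works has a curvature constraint.

Our construction uses more and more topology, and more and more negative curvature, near infinity. It says nothing about manifolds with pinched curvature or of finite topological type.

\subsection{Proof ideas and challenges}

\subsubsection{On the proof of Theorem \ref{thm:routing}}
Directing a beam of geodesics into a given aperture requires focusing, which negative curvature seems to forbid. However, it only forbids focusing within one homotopy class. We glue convex bodies to each other along many tiny discs, and geodesics that pass through different discs are free to converge. This lets us sort geodesics by direction and send each class where we like. An explicit change of metric near the rims of the discs keeps the boundary convex.

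The leftover boundary must then be closed off using almost no volume, which is the main difficulty when $n\ge3$. We attach part of a closed hyperbolic manifold, shrunk by a large factor $\lambda$, using a slow interpolation of metrics in the spirit of Farrell and Jones \cite{FJ}. For this to be useful, the closed manifold must have volume $o(\lambda^n)$. Special cube complexes \cite{HW1,HW2} provide one of volume $O(\lambda^{n-1})$. This is a quantitative separability argument of the kind found in \cite{Scott, BHP, HP}.

\subsubsection{On the proof of Theorem \ref{thm:main}}
We build an increasing sequence of compact manifolds with convex boundary. Up to a null set, the unit tangent bundle of each one is a union of finite geodesic segments, which we lay out along the orbits of the given flow. The flow then dictates which segment should follow which, and Theorem \ref{thm:routing} approximately carries out this instruction. As in the method of Anosov and Katok \cite{AnKa}, the isomorphism appears in the limit.

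\subsection{Organization of paper}
Section \ref{s.prelim} collects background. In \S\ref{s.cap}, we close off convex boundaries. In \S\ref{s.routing}, we prove Theorem \ref{thm:routing}. Section \ref{s.packing} contains two lemmas on measure-preserving flows, and \S\ref{s.realization} proves Theorem \ref{thm:main} and Corollary \ref{cor:examples}.

\section{Preliminaries}\label{s.prelim}

We fix $n\ge2$ and put $d=n-1$. \emph{Area} means $d$-dimensional volume, and $\BB$ is the open unit ball of $\RR^d$.

\subsection{Flux and return maps}\label{s.flux}
Let $m$ denote unnormalized Liouville measure. A unit vector crossing a hypersurface $U$ in a specified direction is determined by its footpoint $x$ and its tangential component $p$, which we call its \emph{momentum}. If $U$ carries an orthonormal frame and $B\subset\BB$, we write $U\times B$ for the set of such vectors with momentum in $B$. The \emph{flux} is the measure $\mu=dx\,dp$. Santal\'o's formula says that $m=\mu\times dt$ in flow coordinates. Hence maps between hypersurfaces that are obtained by following geodesics preserve flux.

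In particular, the return map of $Q'\supset Q$ is a partially defined flux-preserving injection of $P(\beta)$. The time $\tau'$ spent outside $Q$ before returning satisfies
\begin{equation}\label{eq:time}
\int\tau'\,d\mu\le m\big(T^1(Q'\setminus Q)\big).
\end{equation}

We say that partially defined measure-preserving injections $R_j$ \emph{converge in measure} to $R$ if $\mu(R_j^{-1}A\,\triangle\,R^{-1}A)\to0$ for all measurable $A$. Then $f\circ R_j\to f\circ R$ in measure for every measurable map $f$ into a separable metric space. This convergence is preserved by composition.

A \emph{chord} of a compact manifold with convex boundary is an oriented geodesic segment that joins two boundary points through the interior. We use the following consequence of \cite{BR}; see \cite[\S2]{Gui}.

\begin{lemma}\label{lem:trapped}
If a compact connected manifold has negative curvature and non-empty strictly convex boundary, then $m$-almost every unit vector is tangent to a chord.
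\end{lemma}

\subsection{An arithmetic manifold}
A uniform arithmetic lattice of simplest type in $\mathrm{Isom}(\HH^n)$ has a subgroup acting cocompactly on a hyperplane, and it is virtually the fundamental group of a compact special cube complex \cite{HW2, BHW}. Passing to a subgroup of finite index, we fix the following objects.
\begin{itemize}
\item A closed oriented hyperbolic manifold $N_0=\Gamma\backslash\HH^n$.
\item A closed connected oriented hyperbolic $d$-manifold $(V,g_V)$, which is a circle if $n=2$, such that $\RR\times V$ with the metric $dr^2+\cosh^2\! r\,g_V$ covers $N_0$.
\item A $\mathrm{CAT}(0)$ cube complex $\XXX$ with a free cocompact action of $\Gamma$, and a local isometry from $\Gamma\backslash\XXX$ to the Salvetti complex $\SSS$ of a right-angled Artin group.
\end{itemize}
We also need the canonical completion of Haglund and Wise \cite[\S6]{HW1}, in the form used in \cite[\S2]{BHP}.

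\begin{lemma}\label{lem:completion}
Every local isometry from a compact connected cube complex with $k$ vertices to $\SSS$ lifts to an embedding in a cover of $\SSS$ of degree $k$.
\end{lemma}

\subsection{Collars}\label{s.collars}
Consider a metric $dr^2+g_r$, and let $S=\frac12g_r^{-1}\partial_rg_r$ be the shape operator of the slices. For orthonormal vectors $X,X'$ tangent to a slice, we have
\begin{equation}\label{eq:gauss}
K(X,\partial_r)=-\langle(\partial_rS+S^2)X,X\rangle,\qquad
K(X,X')=K_{g_r}(X,X')-\det S|_{X,X'}.
\end{equation}
Here $\det S|_{X,X'}$ is the determinant of the form $\langle S\cdot,\cdot\rangle$ on the span of $X$ and $X'$. The remaining components of the curvature tensor are given by the Codazzi tensor $(\nabla_XS)X'-(\nabla_{X'}S)X$.

Suppose that $g_r=f(r)^2g$, where $g$ is the metric of the unit sphere $S^d$ or of $V$, and put $k=1$ or $k=-1$ accordingly. Then $K\le-1$ if and only if $f''\ge f$ and, when $n\ge3$, also $f'^2-k\ge f^2$. Where $f'\ge0$, the first inequality makes $f'^2-k-f^2$ non-decreasing. So the second only needs to be checked initially.

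\begin{definition}\label{def:standard}
A boundary component is \emph{standard} if it is the slice $r=r_0$ of such a warped collar $r_0-\eps<r\le r_0$, where $f'(r_0)\ge0$ and $f$ extends smoothly past $r_0$ with $f''\ge f$.
\end{definition}

A hyperbolic ball has standard boundary. So does the \emph{funnel}
\[
Z_\eta=[0,1]\times V,\qquad dr^2+\eta^2\cosh^2\!r\,g_V\qquad(0<\eta\le1),
\]
which has $K\le-1$. Its volume is a constant multiple of the area of its \emph{inner boundary} $\{r=0\}$. A geodesic entering there with momentum $p$ satisfies $\sinh r(t)=\sqrt{1-|p|^2}\sinh t$. It therefore crosses the funnel, in a time that depends only on $|p|$.

\begin{lemma}\label{lem:collar}
Let $\Sigma$ be a standard boundary component of a manifold with $K\le-1$. For every large $\lambda$, one can attach to $\Sigma$ a warped collar of arbitrarily small volume, with $K\le -1$ and convex slices, whose curvature is $-\lambda^2$ near its outer boundary. This boundary is strictly convex and umbilic.
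\end{lemma}

\begin{proof}
Just beyond $r_0$, switch to the solution of $f''=\lambda^2f$ with the same value and with slope $\sqrt{\lambda^2f^2+k}$. For large $\lambda$ the slope jumps upwards, so the corner can be rounded off while keeping $f''\ge f$. Stop shortly afterwards.
\end{proof}

\section{Closing off a convex boundary}\label{s.cap}

\subsection{Finite covers of small volume}

\begin{lemma}\label{lem:cover}
There is a constant $C$ with the following property. Let $W$ be a connected cover of $N_0$, and let $A\subset W$ be a non-empty compact set whose preimage in $\HH^n$ is convex. Then $A$ embeds, by a local isometry, in a closed oriented hyperbolic manifold whose volume is at most $C$ times the volume of the $C$-neighborhood of $A$.
\end{lemma}

\begin{proof}
Write $W=\Gamma_W\backslash\HH^n$, and let $\tilde A$ be the preimage of $A$. Fix $o\in\HH^n$ and a vertex $x_0\in\XXX$. Let $\Delta$ be the diameter of $N_0$, and put
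\[
G=\{\gamma\in\Gamma: d(\gamma o,\tilde A)\le\Delta\}.
\]
After translating, we may assume that $1\in G$. Let $\YYY$ be the smallest convex subcomplex of $\XXX$ containing $Gx_0$. It is $\Gamma_W$-invariant.

Write the vertices of $\XXX$ as $\gamma x$, with $x$ in a fixed finite set. We claim that $d(\gamma o,\tilde A)$ is bounded, independently of $W$ and $A$, when $\gamma x\in\YYY$. Suppose not. A convex set far from $\gamma o$ has small visual diameter from that point. Translating by $\gamma^{-1}$ and taking a subsequence, we obtain a vertex $x$ and sets $G_j\subset\Gamma$ such that $x$ lies in the convex hull of each $G_jx_0$, while $G_jx_0$ converges uniformly to a point $\xi$ of the Gromov boundary $\partial\XXX=\partial\HH^n$.

A combinatorial geodesic ray from $x$ to $\xi$ crosses infinitely many hyperplanes. If one of them accumulates at $\xi$, then by convexity and hyperbolicity the ray eventually stays within a uniform distance of it. Only boundedly many hyperplanes meet a ball of given radius, so some hyperplane crossed by the ray does not accumulate at $\xi$. It separates $x$ from a neighborhood of $\xi$, and hence from $G_jx_0$ for large $j$. This contradiction proves the claim.

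The injectivity radius of $W$ is at least that of $N_0$. So the claim bounds the number $k$ of vertices of $\Gamma_W\backslash\YYY$ by a constant times the volume of a bounded neighborhood of $A$. By Lemma \ref{lem:completion}, $\Gamma_W\backslash\YYY$ embeds in a cover $\hat\SSS$ of $\SSS$ of degree $k$. Let $\Gamma'<\Gamma$ be the preimage of $\pi_1(\hat\SSS,\Gamma_Wx_0)$. It contains $\Gamma_W$ and has index at most $k$.

For $\gamma\in G$, the loop in $\SSS$ given by $\gamma$ lifts to a path in $\hat\SSS$ ending at the vertex $\Gamma_W\gamma x_0$. Thus two elements of $G$ in the same right coset of $\Gamma'$ lie in the same right coset of $\Gamma_W$. Now suppose that $\gamma'\in\Gamma'$ and $y,\gamma'y\in\tilde A$. Choose $\gamma$ with $d(\gamma o,y)\le\Delta$. Then $\gamma,\gamma'\gamma\in G$, so $\gamma'\in\Gamma_W$. Hence $A$ embeds in $\Gamma'\backslash\HH^n$.
\end{proof}

\subsection{Ends with prescribed topology}
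An \emph{oriented $0$-surgery} is the change in the boundary of an oriented manifold caused by attaching an oriented $1$-handle. A closed connected $d$-manifold is \emph{admissible} if it can be obtained by finitely many such surgeries from a disjoint union of copies of $S^d$ and $V$, with any orientations.

\begin{lemma}\label{lem:end}
Every admissible $\Sigma$ is diffeomorphic to a component of the ideal boundary of a connected convex cocompact cover $W$ of $N_0$. The other ends of $W$ can be taken to be disjoint Fuchsian ends $(-\infty,0]\times V$.
\end{lemma}

\begin{proof}
This is Klein combination. Start with a copy of $\HH^n$ for each sphere, and a copy of $\RR\times V$ for each copy of $V$. In the latter, label the two ends so that the positive end has the required orientation.

To perform a surgery, choose two disjoint embedded half-spaces in the appropriate ends, away from the sets $(-\infty,0]\times V$. Lift them to half-spaces $\Omega_1,\Omega_2\subset\HH^n$, compatibly with the map to $N_0$. Pairs of fixed points of loxodromic elements of $\Gamma$ are dense, so some $\gamma\in\Gamma$ maps the complement of $\Omega_1$ into $\Omega_2$. Shrink $\Omega_2$ to this image, remove both half-spaces, and glue their boundaries by $\gamma$.

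The result is complete and maps to $N_0$ by a local isometry, so it is a cover. It is compactified by its ideal boundary, which has undergone the desired surgery.
\end{proof}

Let $W_0\subset W$ be a compact convex neighborhood of the convex core with smooth boundary, or a ball if $W=\HH^n$. Let $W_t$ be its closed $t$-neighborhood. Then $\vol W_t=O(e^{dt})$. The end of $W\setminus W_0$ that faces $\Sigma$ is $(0,\infty)\times\Sigma$, with a metric
\begin{equation}\label{eq:end}
dt^2+e^{2t}h_t,\qquad h_t=h_\infty+e^{-2t}h'+e^{-4t}h'',
\end{equation}
where $h_\infty$ is a Riemannian metric on $\Sigma$ and $h',h''$ are symmetric tensors.

\subsection{The cap}

\begin{proposition}\label{prop:cap}
Let $Q$ be a compact oriented manifold with $K\le-1$, let $\Sigma$ be a strictly convex admissible boundary component, and let $\eps>0$. One can replace a collar of $\Sigma$ of width less than $\eps$ by a compact connected manifold of volume less than $\eps$, so that the result is smooth, oriented and has $K\le-1$. Each new boundary component is standard, strictly convex, and at distance at least $1$ from what remains of $Q$.
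\end{proposition}

\begin{proof}
Write the metric on a thin collar as $dr^2+g_r$ for $0\le r\le r_1$, with $\Sigma$ at $r=r_1$ and with $S\ge\kappa>0$. We use two large parameters, choosing first $T$ and then $\lambda$.

\emph{Step 1: increasing the convexity.}
Let $u(r)$ be smooth and non-decreasing, zero near $0$, and equal to $\lambda$ for $r\ge1/\lambda$. Put $w(r)=\exp\int_0^ru$, and consider $dr^2+w^2g_r$. Its shape operator is $S+uI$. In orthonormal frames, the intrinsic curvature of the slices is multiplied by $w^{-2}$, and the Codazzi tensor by $w^{-1}$.

Any $2$-plane has a basis $w^{-1}X$, $w^{-1}\cos\theta\,X'+\sin\theta\,\partial_r$, where $X,X'$ are $g_r$-orthonormal. (If $n=2$, then $\theta=\pi/2$.) Call the second basis vector $X''$, and let $\mathcal R$ be the original curvature tensor. We have
\[
\det(S+uI)|_{X,X'}\ge w^{-2}\det S|_{X,X'}+2\kappa u
\quad\text{and}\quad u'\ge0.
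\]
So by \eqref{eq:gauss}, the new curvature of the plane is at most
\[
\mathcal R(X,X'',X'',X)-2\kappa u\le -w^{-2}-2\kappa u\le-1+2ru-2\kappa u.
\]
This is at most $-1$ for $r\le\kappa$.

\emph{Step 2: interpolating to a hyperbolic metric.}
For $r\ge1/\lambda$ we have $\lambda w(r)=e^{\rho+\lambda r}$, where $|\rho-\log\lambda|\le1$. Multiply the metric by $\lambda^2$ and put $t=\rho+\lambda r$. It becomes $dt^2+e^{2t}g_{(t-\rho)/\lambda}$.

Take $W$ from Lemma \ref{lem:end} and $h_t$ from \eqref{eq:end}. Fix a smooth $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. For $\rho+1\le t\le t_1:=\rho+1+T$, use the metric $dt^2+e^{2t}k_t$, where
\[
k_t=\Big(1-\chi\big(\tfrac{t-\rho-1}{T}\big)\Big)g_{(t-\rho)/\lambda}+\chi\big(\tfrac{t-\rho-1}{T}\big)h_t.
\]
The metrics $k_t$ stay in a fixed $C^\infty$-compact set of metrics. Their first two $t$-derivatives are $O(1/T+1/\lambda)$ in $C^1$. Hence the shape operator is $I+O(1/T+1/\lambda)$, and its $t$-derivative is $O(1/T+1/\lambda)$. The intrinsic and Codazzi terms are $O(e^{-t})$. For large $T$ and $\lambda$, the curvature is therefore at most $-1/2$. We fix such a $T$.

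\emph{Step 3: closing up.}
By Lemma \ref{lem:cover}, $W_{t_1+1}$ embeds in a closed hyperbolic manifold $N$ of volume $O(e^{dt_1})=O(\lambda^{d})$. Remove from $N$ the interior of the part of $W_{t_1}$ that lies outside the Fuchsian ends. What remains is bounded by $\{t_1\}\times\Sigma$ and by totally geodesic copies of $V$, whose number does not depend on $\lambda$. Attach the component containing $\{t_1\}\times\Sigma$ to our collar, and divide the metric by $\lambda^2$ again. The new part has $K\le-1$ and volume $O(\lambda^{d-n})=O(1/\lambda)$.

Finally, attach to each copy of $V$ the collar $[0,1]\times V$ with metric $dr^2+f^2g_V$. Here $f(0)=1/\lambda$, $f'(0)=0$ and $f''=qf$, where $q\ge1$ is smooth, equals $\lambda^2$ near $0$, and has $\int_0^2q\le3$. The gluing is smooth, and $K\le-1$ by \S\ref{s.collars}. Since $f=O(1/\lambda)$, these collars have volume $O(\lambda^{-d})$. Taking $\lambda$ large completes the proof.
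\end{proof}

\section{Prescribing the return map}\label{s.routing}

\subsection{Lenses and windows}
Call a piece of boundary \emph{round} if it is strictly convex and umbilic, and the curvature near it is a non-positive constant. Slice off a small cap of a round boundary by a totally geodesic hyperplane perpendicular to a normal geodesic. This leaves a totally geodesic metric disc, which we call a \emph{window}. Near the window, the manifold is rotationally symmetric about that geodesic.

We identify a vector crossing the window with the vector in which the same geodesic crosses the removed cap. This preserves flux. As the cap shrinks, it changes footpoints and momenta by $o(1)$, and it accounts for all but a proportion $o(1)$ of the flux through the cap.

A \emph{lens} is an intersection of two balls. A \emph{device} is a finite disjoint union of oriented lenses, with finitely many disjoint windows cut in their faces. Some windows are glued in pairs by orientation-reversing isometries, and the others are \emph{free}. A \emph{ray} is a geodesic that continues straight across the interiors of glued windows. It is lost if it meets any boundary point that is not in the interior of a window.

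\begin{lemma}\label{lem:vitali}
Let $U_1,\dots,U_k$ be disjoint open pieces of round boundary with the same finite area. Given $\eps>0$, there are $t_1,\dots,t_N<\eps$ and disjoint closed caps $D_{il}\subset U_i$, cut off by windows of radius $t_l$, that cover all but area $\eps$ of each $U_i$.
\end{lemma}

\begin{proof}
There is $c=c(d)>0$ such that, for all small $t$, an open piece $U$ contains at least $c\area(U)t^{-d}$ disjoint caps with window radius $t$. Remove the same number of these from each $U_i$, and repeat with a smaller $t$. The areas removed from the different $U_i$ agree up to a factor that is as close to $1$ as we wish. Each round removes a fixed proportion of the smallest remainder, so finitely many rounds suffice.
\end{proof}

Suppose that $U$ and $U'$ have equal area and carry uniformly continuous frames. Cut windows as in Lemma \ref{lem:vitali}, and glue corresponding windows so that the frames at the centers of the caps match. We call this a \emph{seam}. For a fixed open set $E\subset\BB$, all but flux $o(1)$ of the rays leaving through $U\times E$ then enter through $U'\times E$, as $\eps\to0$.

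\subsection{A Euclidean device}

\begin{lemma}\label{lem:device}
Suppose we are given finitely many pairs $\{(i,B),(i',B')\}$, where $i,i'\in\{1,\dots,k\}$ and $B,B'$ are congruent open cubes with closures in $\BB$. Assume that all the sets $\{i\}\times B$ which occur are disjoint, and let $\eps>0$.

There is a Euclidean device whose free windows are framed unit discs $D_1,\dots,D_k$, with the following property. For each pair, all but a proportion $\eps$ of the rays entering through $D_i\times B$ leave as reverses of rays entering through $D_{i'}\times B'$.
\end{lemma}

\begin{proof}
It is enough to obtain an error of $O(\eps)$. Let $D$ be the unit disc of $\RR^d\times\{0\}\subset\RR^n$, and let $H$ be a large parameter.

\emph{Sorting by direction.}
For each $i$, take a copy of the half-ball $\{|x|\le H,\ x_n\ge0\}$, and let $D_i$ be its copy of $D$. A ray entering at $x\in D$ with momentum $p$ has direction $\omega=(p,\sqrt{1-|p|^2})$. It reaches the hemisphere at the point $H\omega+O(1)$, with momentum
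\[
-H^{-1}\pi_\omega x+O(H^{-2}),
\]
where $\pi_\omega$ is the orthogonal projection to $\omega^\perp$. Using a fixed continuous frame on the open hemisphere, we view $E_\omega=\pi_\omega D$ as a centered ellipsoid in $\RR^d$.

For a cube $B$, let $\Omega$ be its set of directions, and put $s=\area\Omega$. The flux of $D\times B$ is $b=\int_\Omega\area E_\omega\,d\omega$. After subdividing the pairs of cubes, we may assume that there is a centered ellipsoid $E$ with
\[
s\area E=b,\qquad \area(E\,\triangle\,E_\omega)\le\eps\area E\quad\text{for all }\omega\in\Omega.
\]
For large $H$, all but flux $2\eps b$ of the rays entering through $D_i\times B$ reach $H\Omega\times H^{-1}E$. The latter set also has flux $b$, so the converse holds with the same error. Define $\Omega',s',E'$ in the same way for $B'$. Then $s\area E=s'\area E'$.

\emph{Matching the two beams.}
For each pair, define $c>0$ by
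\[
c^d=s/\area E'=s'/\area E.
\]
Take the lens formed by two balls of radius $cH^2$, centered at $z=0$ and $z'=(0,\dots,0,cH^2)$. Near $z$ its boundary is a sphere centered at $z'$, and vice versa. Let $U$ be the piece of boundary near $z$ that projects to $cHE'\subset\RR^d$. Let $U'$ be the piece near $z'$ that projects to $cHE$. Give them frames that converge to the standard basis as $H\to\infty$.

Consider a ray entering $U$ over the point $cHy$, with momentum $H^{-1}q$, where $y\in E'$ and $q\in E$. The inward normal there points at $z'$, so the ray arrives over the point $cHq+O(1)$. The $\RR^d$-components of its direction and of the outward normal at that point are $H^{-1}(q-y)$ and $H^{-1}q$, up to $O(H^{-2})$. Its momentum on arrival is therefore $-H^{-1}y+O(H^{-2})$. Thus the lens carries $U\times H^{-1}E$ to $U'\times H^{-1}E'$, up to flux $o(1)$ as $H\to\infty$.

\emph{Assembly.}
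By the choice of $c$, the ratios $\area U/\area(H\Omega)$ and $\area U'/\area(H\Omega')$ tend to $1$. Fix a large $H$, and trim these sets so that the areas agree exactly. Join $H\Omega$ to $U$, and $U'$ to $H\Omega'$, by fine seams. An ellipsoid has a reflection symmetry, so the gluings can be chosen to reverse orientation.

Up to flux $O(\eps b)$, the rays from $D_i\times B$ now enter the half-ball $i'$ through $H\Omega'\times H^{-1}E'$. Since $E'=-E'$, they are reverses of rays from $D_{i'}\times B'$, up to another such error.

It remains to turn the half-balls into lenses. Replace each flat face by a sphere of very large radius through $\partial D$, and slice off the cap bounded by $\partial D$. By convexity, the rays above are unaffected.
\end{proof}

\subsection{Restoring convexity}
Gluing two windows creates a reflex corner along their common rim. We now remove it.

\begin{lemma}\label{lem:rim}
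Suppose that two windows in round boundaries of ambient curvature $-1$ are glued by an isometry. By a change in an arbitrarily small neighborhood of the rim, which adds arbitrarily little volume, one can make the boundary smooth and strictly convex there while keeping $K\le-1$.
\end{lemma}

\begin{proof}
Use Fermi coordinates about the axis of the window. A neighborhood of the window is $\{r\le h_0(z),\ |z|<\eta\}$, with the metric
\begin{equation}\label{eq:fermi}
dr^2+a^2dz^2+\sinh^2\!r\,g_{S^{n-2}}
\end{equation}
and $a=\cosh r$. Here $\eta$ is as small as we like, and $h_0>0$ is smooth except for a corner at $z=0$. Replace $h_0$ by a nearby smooth function $h$ that agrees with it for $|z|\ge\eta/2$.

Now allow any positive function $a(r,z)$ in \eqref{eq:fermi}. This is a warped product over the $(r,z)$-plane, on which the Hessian of $\sinh r$ is diagonal. So the curvature operator is diagonal, and its sectional values are among
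\[
-a_{rr}/a,\qquad -(a_r/a)\coth r,\qquad -1.
\]
The boundary $r=h(z)$ is strictly convex in the spherical directions, because its outward normal increases $r$. By computing the Hessian of $r-h(z)$, we see that its remaining principal curvature has the sign of
\[
\mathcal K=-h''+aa_r+2\frac{a_r}{a}h'^2+\frac{a_z}{a}h'.
\]
Let $\mathcal K_0$ be this function for $a=\cosh r$. It is positive for $|z|\ge\eta/2$.

Choose a smooth $\chi(z)\ge0$, compactly supported in $(-\eta,\eta)$ and equal to $1$ for $|z|\le\eta/2$. Given $\Lambda>0$ and a small $\eps\in(0,1)$, choose a smooth $\psi$ on $(-\infty,0]$ which vanishes on $(-\infty,-\eps]$ and has $\psi'''\ge0$ and $\psi'(0)=\Lambda$. Then $0\le\psi\le\eps\psi'\le\eps^2\psi''$. Put
\[
a=\cosh r+\chi(z)\psi(r-h(z)).
\]
We have $a_{rr}\ge a$ and $a_r\coth r\ge a$, so $K\le-1$.

On the boundary, $a_r=\sinh h+\chi\Lambda$ and $a_z=\chi'\psi(0)-\chi\Lambda h'$. As $\eps\to0$ with $\Lambda$ fixed, we have $a\to\cosh r$ uniformly, and
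\[
\mathcal K\longrightarrow\mathcal K_0+\chi\Lambda\Big(\cosh h+\frac{h'^2}{\cosh h}\Big)
\]
uniformly. Choose $\Lambda$ so that this limit is positive, and then choose $\eps$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:routing}]
Let $\{C_a\}$ be a finite measurable partition of $P(\beta)$, put $C_{ab}=C_a\cap R^{-1}C_b$, and let $\eps>0$. It suffices to find $Q'\supset Q$ satisfying (ii), with $\vol(Q'\setminus Q)<\eps$, whose return map $R'$ satisfies
\begin{equation}\label{eq:goal}
\mu(C_a\cap R'^{-1}C_b)>\mu(C_{ab})-\eps\quad\text{for all }a,b.
\end{equation}
Indeed, apply this to an increasing generating sequence of partitions, with $\eps\to0$ fast enough. We get $\liminf\mu(A'\cap R_j^{-1}A)\ge\mu(A'\cap R^{-1}A)$ for all measurable $A,A'$. Taking $A'=R^{-1}A$ gives (iii).

Attach collars to $\beta$ by Lemma \ref{lem:collar}, with the same $\lambda\ge1$ for all components. Let $\beta^+$ be the new round boundary. Following geodesics across the collars, we regard $P(\beta)$ as a subset of $P(\beta^+)$.

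Fix a frame on $\beta^+$ that is continuous off a closed null set. Approximate the disjoint sets $C_{ab}$ in measure by disjoint unions of boxes $\beta_i\times B$. Here $\beta_1,\dots,\beta_k$ are disjoint small open sets of equal area, on which the frame is uniformly continuous, and the sets $B$ are cubes of a fine grid. Since $R$ is a flux-preserving involution, $\mu(C_{ab})=\mu(C_{ba})$. After discarding boxes of small total flux, we can thus pair the boxes of $C_{ab}$ with those of $C_{ba}$, never pairing a box with itself.

Apply Lemma \ref{lem:device} to this pairing. The device is specified by finitely many radii, centers and gluing maps. For small $t$, we can build it in curvature $-\lambda^2$ with all radii and distances between centers multiplied by $t$. After rescaling, these copies converge to the Euclidean device as $t\to0$. The rays of Lemma \ref{lem:device} cross the interiors of the windows transversally. So for small $t$ the copies satisfy the conclusion of that lemma, with at most twice the error.

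Use Lemma \ref{lem:vitali} to almost cover $\beta_1,\dots,\beta_k$ by windows of small radii $t_1,\dots,t_N$, cut inside the collars. For each $l$, take the device at scale $t_l$, and glue its free window $D_i$ to the $l$-th window of $\beta_i$, matching frames. We choose the orientation of the frame on $\beta^+$ at the outset so that these gluings reverse orientation. Since $\sum_lt_l^{d}$ is bounded, the added volume is $O(\sum_lt_l^n)=O(\max_l t_l)$.

Now all but an arbitrarily small flux of the rays leaving through a box come back as reverses of rays leaving through its partner. This gives \eqref{eq:goal}. By gluing a few more pairs of tiny windows, we make the space connected.

Round off the convex edges of the lenses, and apply Lemma \ref{lem:rim}, suitably rescaled, to all the rims. The boundary, apart from $\partial Q\setminus\beta$, is now smooth and strictly convex. It is obtained from $\beta^+$ and a collection of spheres by oriented $0$-surgeries, so its components are admissible. (If $n=2$, they are circles.) Close them off by Proposition \ref{prop:cap}.

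These last changes take place in an arbitrarily thin neighborhood of the boundary of the glued space. The rays responsible for \eqref{eq:goal} are compact segments disjoint from that boundary, so all but an arbitrarily small flux of them are unaffected.
\end{proof}

\section{Packing chords into a flow}\label{s.packing}

From now on, we fix a free reversible flow $(Y,\nu,F_t,\iota)$, and we ignore null sets.

\subsection{Chord families and towers}

\begin{definition}
A \emph{chord family} $\CCC$ is a standard non-atomic finite measure space $(C,\mu)$, with a measure-preserving involution $c\mapsto\bar c$ without fixed points and an integrable length function $\tau(c)=\tau(\bar c)>0$. Its \emph{total space} is $\{(c,t):0<t<\tau(c)\}$, with the measure $\mu\times dt$ and the reversal $(c,t)\mapsto(\bar c,\tau(c)-t)$. We write $\flux\CCC=\mu(C)$, and we call $|\CCC|=\int\tau\,d\mu$ its \emph{mass}.

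A \emph{packing} of $\CCC$ is a measure-preserving injection of its total space into $Y$, of the form $(c,t)\mapsto F_ty(c)$, which carries the reversal to $\iota$. The orbit segments in the image form a \emph{tower}.
\end{definition}

A segment and its image under $\iota$ lie on different orbits. We can therefore choose measurably one member of each pair $\{c,\bar c\}$, and of each pair of segments in a tower. All operations below are performed on the chosen members and extended by reversal.

Flux is the invariant transverse measure of the flow. In particular, removing one tower from another leaves a tower whose flux is at most the sum of the two fluxes.

There are towers of mass $1$ with arbitrarily small flux. Indeed, by the Ambrose--Kakutani theorem \cite{AmKa} and Rokhlin's lemma, an aperiodic flow has a complete cross-section $\Sigma$ of arbitrarily small flux. Cut the orbits at $\Sigma\cup\iota\Sigma$.

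\subsection{Making room}

\begin{lemma}\label{lem:greedy}
Let $\CCC$ be a chord family with lengths at most $l$, and let $\TTT$ be a tower with $|\TTT|\ge|\CCC|+l\flux\TTT$. Then $\CCC$ can be packed inside the segments of $\TTT$.
\end{lemma}

\begin{proof}
Call a segment \emph{open} if its unused length is at least $l$. In each round, use a measure-preserving map to match unplaced chords with open segments until one of the two sets is exhausted. Place each matched chord at the start of the unused part of its segment.

If chords remain after every round, then every open segment receives a chord in every round. As $\CCC$ has finite flux, almost every segment eventually ceases to be open. The mass placed is then at least $|\TTT|-l\flux\TTT\ge|\CCC|$, so almost every chord is placed.
\end{proof}

\begin{lemma}\label{lem:room}
Let $\Phi$ be a packing of $\CCC$, and suppose that $\phi=1-|\CCC|>0$. Let $\EEE$ be a chord family with $|\EEE|\le\phi/4$. Then there is a packing of $\CCC\sqcup\EEE$ which agrees with $\Phi$ outside a subfamily of $\CCC$ of mass at most $3|\EEE|/\phi$.
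\end{lemma}

\begin{proof}
First suppose that the lengths in $\EEE$ are at most $l$, and assume only that $|\EEE|\le\phi/2$. Lengths are integrable, so after increasing $l$ the chords of $\CCC$ longer than $l$ have flux at most $\phi/(4l)$. Take a tower of mass $1$ and flux at most $\phi/(8l)$. Remove from it the packed chords that are longer than $l$, and those that contain an endpoint of one of its segments.

What remains is a tower of flux at most $\phi/(2l)$ that contains all the unused space. Every packed chord that meets it lies in one of its segments and has length at most $l$. By Lyapunov's convexity theorem, some collection $\TTT$ of its segments carries exactly the proportion $\theta=2|\EEE|/\phi$ of its flux, of its mass, and of the unused space.

The unused space in $\TTT$ has measure $2|\EEE|$, while $l\flux\TTT\le|\EEE|$. By Lemma \ref{lem:greedy}, we can repack the chords lying in $\TTT$, together with $\EEE$, inside $\TTT$. This moves mass at most $2|\EEE|/\phi$.

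In general, let $\EEE_j$ consist of the chords of $\EEE$ with length in $(j-1,j]$, and add these families one at a time. The unused space always has measure at least $3\phi/4$, so step $j$ moves mass at most $3|\EEE_j|/\phi$. By the Borel--Cantelli lemma, almost every chord moves only finitely often. The final positions give the required packing.
\end{proof}

\section{Realizing a reversible flow}\label{s.realization}

\subsection{Strategy}
A \emph{block} is a compact connected oriented $n$-manifold $M$ with $K\le-1$, whose boundary is non-empty, strictly convex and standard. By Lemma \ref{lem:trapped} and Santal\'o's formula, $T^1M$ is the total space of a chord family of mass $|M|:=m(T^1M)$. The two \emph{ends} of a chord are its final velocity and the reverse of its initial velocity. Both belong to $P(\partial M)$.

Given a packing of a block, we cut the orbits of $Y$ into long tracks, and we fill the gaps in these tracks with chords of small hyperbolic balls. We then ask Theorem \ref{thm:routing} to join consecutive chords, and to send the two ends of each track out through a funnel. Long tracks have little flux, so the funnel has width $1$ but little volume. This is what makes the limit both complete and of finite volume. The few geodesics that do not behave as planned are accommodated by Lemma \ref{lem:room}.

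\subsection{The inductive step}

\begin{proposition}\label{prop:step}
Let $M$ be a block with $|M|<1$, and let $\Phi:T^1M\to Y$ be a packing. Let $\mathcal A$ be a finite collection of measurable subsets of $T^1M$, and let $0<\eps<1$. Then there is a block $M'\supset M$ with
\[
d(M,\partial M')\ge1,\qquad 1-\eps<|M'|<1,
\]
and a packing $\Phi':T^1M'\to Y$ such that $\nu(\Phi'A\,\triangle\,\Phi A)<\eps$ for all $A\in\mathcal A$.
\end{proposition}

\begin{proof}
Put $a=\eps(1-|M|)/100$ and $\delta=\eps a/1000$. Choose $D$ so that all but a proportion $\delta$ of the geodesics entering the inner boundary of a funnel cross it in time less than $D$. By \S\ref{s.collars}, $D$ does not depend on the funnel. The parameter $L$ below is large compared with all of these data.

\emph{Step 1: tracks.}
Use Lemma \ref{lem:room} to add an auxiliary chord family of mass $a$, all of whose lengths equal $L^2$. This changes $\Phi$ on mass at most $3\eps/100$. Call the new packing of $T^1M$ by the name $\Phi_1$. The auxiliary family serves only to reserve space.

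Remove the reserved space from a tower of mass $1$ and flux at most $L^{-2}$. This leaves a tower of mass $1-a$ and flux at most $2L^{-2}$. Cut from each of its segments as many pieces of length $L+2D+2$ as possible. The middle part of length $L$ of each piece is a \emph{track}. The tracks have flux at most $1/L$ and mass $1-a-O(1/L)$. We take $L$ so large that this mass exceeds $1-a-\delta$.

Call a chord of $M$ \emph{stray} if $\Phi_1$ does not place it inside a track. The stray chords of length at most $\sqrt L$ have mass $O(L^{-1/2})$. The mass of all chords of $M$ longer than $\sqrt L$ tends to $0$. So for large $L$, the stray chords have mass at most $\delta$.

\emph{Step 2: trains.}
Discard the positions of the stray chords. The unused parts of the tracks form a tower of finite flux $w$. Given $l>0$, Lemma \ref{lem:greedy} lets us pack into them the chords of a finite disjoint union $B$ of hyperbolic balls of diameter at most $l$, leaving measure at most $lw$ unused. Almost every track now holds finitely many chords. Slide them to the start of the track so that they abut. We call the result a \emph{train}, and we ignore empty tracks.

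Each chord moves by at most the unused length of its track, which tends to $0$ in measure as $l\to0$. Translation is continuous in $L^1(\RR)$. So for small $l$, the sliding changes the image of the non-stray part of each $A\in\mathcal A$ by measure at most $\delta$. We fix such an $l$ with $lw\le\delta$, and call the packing of the trains $\Phi_2$. The trains have mass between $1-a-2\delta$ and $1-a$.

\emph{Step 3: the new block.}
Let $Z$ be a funnel, and let $P_Z$ be the set of outward vectors along its inner boundary. We choose $Z$ so that $\mu(P_Z)$ equals the flux of the trains. This is at most $1/L$, so for large $L$ such a funnel exists and $m(T^1Z)\le\delta$.

Let $Q=M\sqcup B\sqcup Z$, and let $\beta$ be all of $\partial Q$ except the outer boundary of $Z$. Define a flux-preserving involution $R$ of $P(\beta)$ as follows.
\begin{itemize}
\item It exchanges two ends of chords that abut in a train.
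\item It exchanges the extreme ends of the trains with the vectors of $P_Z$, by any measure-preserving bijection.
\item It fixes the ends of stray chords.
\end{itemize}
Let $Q_j$ be given by Theorem \ref{thm:routing}. These are blocks with $d(M,\partial Q_j)\ge1$. For large $j$,
\[
1-\eps<1-a-2\delta\le|Q_j|\le1-a+3\delta<1.
\]

\emph{Step 4: the new packing.}
Call a train \emph{good} if both funnel chords attached to it by $R$ are shorter than $D$. The other trains have flux at most $2\delta/L$, and hence mass at most $2\delta$. Choose one train from each reversed pair of good trains, and let $E\subset P_Z$ be the set of vectors attached to their initial ends. For $v\in E$, let $y(v)\in Y$ be the initial point of the train, and let $N(v)$ be its number of chords.

Let $\sigma$ exchange the two ends of each chord of $M\sqcup B$. The chords of the train of $v$ have final velocities $(\sigma R)^iv$ for $1\le i\le N(v)$, and
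\[
R(\sigma R)^{N(v)}v\in P_Z\setminus E.
\]
The geodesic of $Q_j$ through $v$ is described by the same expressions with $R_j$ in place of $R$. On each set $\{N(v)=N\}$, these finitely many maps converge in measure as $j\to\infty$. Hence the lengths of the successive chords converge in measure. By \eqref{eq:time}, the times spent outside $Q$ between them tend to $0$ in measure.

Consequently there are sets $E_j\subset E$, with $\mu(E\setminus E_j)\to0$, on which the following holds. The chord of $Q_j$ through $v$ crosses $Z$ in time less than $D$ before reaching $v$. After a further time less than $L+1$, it re-enters $Z$ by the reverse of a vector of $P_Z\setminus E$. It then crosses $Z$ in time less than $D$.

Distinct $v\in E_j$ give distinct chords, no two of which are reverses of each other. Along these chords and their reverses, put
\[
\Psi_j(g_tv)=F_ty(v),\qquad\Psi_j(-g_tv)=\iota F_ty(v).
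\]
Each chord lands in the piece of length $L+2D+2$ around its track, and $v\mapsto y(v)$ preserves flux. So $\Psi_j$ is a packing that avoids the reserved space. Its mass is at least that of the good trains minus $o(1)$. The remaining chords of $Q_j$ therefore have mass at most
\[
\delta+2\delta+m(T^1Z)+o(1)\le5\delta.
\]

Let $A\in\mathcal A$. The indicator function of $A$ along a chord is a measurable function of the end of that chord, with values in $L^1(\RR)$. So the indicator of $\{t:g_tv\in A\}$ converges in $L^1(\RR)$, in measure with respect to $v\in E$, to the indicator of $\{t:F_ty(v)\in\Phi_2A\}$. The same holds for $-A$. All these functions are supported in a fixed interval. By bounded convergence, the image of $A$ under $\Psi_j$ converges in measure to the part of $\Phi_2A$ that lies in good trains.

Fix a large $j$ and put $M'=Q_j$. The packing $\Psi_j$ leaves measure at least $a$ unused. By Lemma \ref{lem:room}, there is a packing $\Phi'$ of all of $T^1M'$ that differs from $\Psi_j$ on mass at most $15\delta/a$. Changing a packing on mass $x$ changes the image of any set by measure at most $2x$. Adding up the errors of the four steps gives
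\[
\nu(\Phi'A\,\triangle\,\Phi A)\le\frac{6\eps}{100}+\frac{30\delta}{a}+20\delta<\eps.\qedhere
\]
\end{proof}

\subsection{The limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A complete negatively curved manifold has only countably many closed geodesics. No orbit of the geodesic flow is reversed onto itself, since $g_tv=-v$ would give $g_{t/2}v=-g_{t/2}v$. So the geodesic flow is free.

Conversely, fix a free reversible flow. Let $M_1$ be a small hyperbolic ball, packed by Lemma \ref{lem:room} with $\CCC$ empty. Apply Proposition \ref{prop:step} repeatedly, with $\eps=2^{-k}$ and a collection $\mathcal A_k$ at step $k$. This gives blocks $M_1\subset M_2\subset\cdots$ and packings $\Phi_k$.

We choose the collections $\mathcal A_k$ to be increasing, with two further properties. First, for each $i$, their union contains a dense subset of the measure algebra of $T^1M_i$. Second, $\mathcal A_k$ contains $\Phi_k^{-1}Y_1,\dots,\Phi_k^{-1}Y_k$, where $(Y_i)$ is a fixed dense sequence in the measure algebra of $Y$.

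Let $M=\bigcup_kM_k$. It is a smooth connected oriented manifold without boundary, and it has $K\le-1$. A path from $M_k$ to the complement of $M_{k+l}$ has length at least $l$. So closed bounded sets are compact, and $M$ is complete. Also $m(T^1M)=\lim_k|M_k|=1$, so $M$ has finite volume.

For $A\in\bigcup_k\mathcal A_k$, the sequence $\Phi_kA$ is Cauchy in the measure algebra of $Y$. The maps $\Phi_k$ are isometric, so by density the same holds for every measurable $A\subset T^1M_i$ and every $i$. The limits define a measure-preserving homomorphism $\Theta$ from the measure algebra of $(T^1M,m)$ to that of $(Y,\nu)$. For $i\le k$ and $k\ge 2$, we have
\[
\nu\big(Y_i\,\triangle\,\Theta(\Phi_k^{-1}Y_i)\big)\le(1-|M_k|)+\sum_{l\ge k}2^{-l}\le2^{2-k}.
\]
The image of $\Theta$ is closed, so $\Theta$ is onto.

Let $A\subset T^1M_i$ and $k>i+|t|$. The orbit segments from $A$ to $g_tA$ stay inside chords of $M_k$, so $\Phi_k(g_tA)=F_t\Phi_kA$. We also have $\Phi_k(-A)=\iota\Phi_kA$. Hence $\Theta$ intertwines the two actions of $\mathrm{Isom}(\RR)$ on the measure algebras. By Mackey's point realization theorem \cite{Mackey}, such an isomorphism is induced by an equivariant isomorphism between invariant sets of full measure.
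\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
In each case we exhibit a free reversible flow and apply Theorem \ref{thm:main}. For (b), use $\iota(x)=-x$ on $\RR^2/\mathbb Z^2$, which preserves only the orbits of its four fixed points. For (a), take the product of this example with the trivial action on $[0,1]$. For (c), let $\iota$ exchange the two factors. It can preserve the orbit of $(x,y)$ only if $y$ lies on the orbit of $x$, which is a null event. For (d), take the disjoint union of $(F_t)$ and $(F_{-t})$, and let $\iota$ exchange the two copies.
\end{proof}

\end{document}
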